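\documentclass{amsart}
\usepackage{amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\def\co{\colon\thinspace}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title{Symplectic sums and exotic rational homology four-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{57K40, 57K43, 57R55}

\begin{abstract}
We construct a closed oriented $4$-manifold which has finite fundamental group and the rational homology of $S^4$, and which admits infinitely many smooth structures. The manifold is assembled from two copies of the product of two pairs of pants, by a version of the symplectic sum in which the summands have corners and one gluing map reverses the sign of the symplectic form. The smooth structures come from knot surgery along a torus whose lifts to the universal cover are homologically essential. We also obtain a minimal symplectic $4$-manifold with finite fundamental group and the intersection form of $S^2\times S^2$ that carries a free antisymplectic involution.
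\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed, connected, oriented smooth $4$-manifold with finite fundamental group. Its Euler characteristic is $\chi(M)=2+b_2(M)$. Thus $\chi(M)\geq 2$, with equality exactly when $M$ is a \emph{rational homology sphere}, meaning that $H_*(M;\Q)\cong H_*(S^4;\Q)$. One of the guiding questions of four-dimensional topology is how small $M$ can be if it is to have more than one smooth structure.

Much of the progress on this question has come from the symplectic sum of Gompf \cite{G} and McCarthy--Wolfson \cite{MW}. Usher \cite{U} determined when a sum along surfaces of positive genus is minimal. Together with the irreducibility theorem of \cite{HK}, this gives a way of recognizing that a simply connected sum is exotic, and it was used for instance for the exotic $\mathbb{C}P^2\#2\overline{\mathbb{C}P^2}$ of Akhmedov and Park \cite{AP}. Smaller values of $b_2$ were reached by dividing such manifolds by free involutions. Levine, Lidman and Piccirillo \cite{LLP} found exotic definite manifolds with $\pi_1=\Z/2$ and $b_2=4$, and Stipsicz and Szab\'o \cite{SS} brought $b_2$ down to $1$; see \cite{BSS} for other cyclic groups. In signature zero, Baykur \cite{B2} has recently obtained exotic copies of $\#_3(S^2\times S^2)$, and exotic manifolds with $\pi_1=\Z/2$ and $b_2=2$.

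There remains the case $b_2=0$. Nonorientable examples go back to the exotic $\R P^4$ of Cappell and Shaneson \cite{CS}, but to our knowledge no closed orientable $4$-manifold with $b_2=0$ has been shown to have two smooth structures. Our main result is the following.

\begin{theorem}\label{main}
There is a closed oriented smooth $4$-manifold $M$ such that:
\begin{itemize}
\item[(i)] $M$ is a rational homology sphere, and $\pi_1(M)$ is finite and solvable.
\item[(ii)] There are infinitely many pairwise nondiffeomorphic smooth manifolds which are homeomorphic, and smoothly $s$-cobordant, to $M$. Their universal covers are symplectic and pairwise nondiffeomorphic.
\end{itemize}
\end{theorem}

So exotic smooth structures occur at the least Euler characteristic that a finite fundamental group allows. The proof uses the nontriviality of $\pi_1(M)$ in an essential way, and says nothing about $S^4$ itself.

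The main difficulty is to find a rational homology sphere which has both a symplectic double cover and a small fundamental group. The double cover must have $\chi=4$ and signature zero. Many symplectic manifolds with these invariants have been built by sums and Luttinger surgeries, but they tend to be aspherical; see \cite{B1} and \cite{APY}. The argument of \cite{B1}, which follows Edmonds \cite{E}, cuts such a manifold into bundles of bordered surfaces over bordered surfaces, four of which meet along each corner torus. We use building blocks of the same kind, but we let three, four or five of them meet along a torus. The tori where three blocks meet are what make the fundamental group collapse.

Symplectic gluings with corners appear in Symington's $3$-fold sum \cite{Sy} and in the pinwheels of Fintushel and Stern \cite{FS2}, and our use of fans is modeled on Mikhalkin's pair-of-pants decompositions \cite{Mi}. We shall construct the gluing that we need directly. The strategy of detecting a smooth structure in a finite cover is that of \cite{LLP} and \cite{SS}.

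Theorem \ref{main} and its proof have two further consequences. The first includes exotic manifolds with the rational homology of $S^1\times S^3$.

\begin{cor}\label{sums}
For all $k,l\geq 0$, the manifold $M\#k(S^1\times S^3)\#l\overline{\mathbb{C}P^2}$ has infinitely many smooth structures.
\end{cor}

\begin{cor}\label{quadric}
There is a minimal symplectic $4$-manifold, neither rational nor ruled, which has finite fundamental group and the intersection form of $S^2\times S^2$, and which admits a free antisymplectic involution.
\end{cor}

We construct $M$ in Section \ref{constr}, together with a distinguished torus $T\subset M$. In Section \ref{group} we show that $\pi_1(M)$ is finite, that a primitive loop on $T$ has a push-off which is contractible in $M\setminus T$, and that the lifts of $T$ to the universal cover are homologically essential. In Section \ref{surgery} these three facts are combined with the knot surgery of \cite{FS1} to prove Theorem \ref{main}. The corollaries are proved in Section \ref{cors}.

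\section{Two products of pairs of pants form a closed manifold}\label{constr}

\subsection{The gluing pattern}
Consider the directed graph with two vertices $u,v$ and six edges: loops $x,y$ at $u$, loops $z,w$ at $v$, an edge $e$ from $u$ to $v$, and an edge $f$ from $v$ to $u$. The table lists five closed directed paths, written as cyclic words. The $i$th letter of a word is given an integer \emph{weight} $a_i$ and a vector $\rho_i\in\Z^2$.
\[
\begin{array}{l|l|l}
\text{word}&\text{weights}&\text{vectors}\\ \hline
xxy&1,1,1&(1,0),(0,1),(-1,-1)\\
efyy&1,0,-1,0&(1,0),(0,1),(-1,0),(-1,-1)\\
ezzf&0,0,0,0&(1,0),(0,1),(-1,0),(0,-1)\\
ewwfx&-1,-1,1,0,-2&(1,0),(0,1),(-1,1),(1,-2),(1,-1)\\
zw&0,0&(1,0),(0,1)
\end{array}
\]
The following properties can be read off from the table.
\begin{itemize}
\item[(W1)] Each of the $18$ directed paths of length two occurs exactly once as a pair of cyclically consecutive letters.
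\item[(W2)] Each letter occurs three times, and its three weights add up to zero.
\item[(W3)] In each word, $\rho_{i-1}+a_i\rho_i+\rho_{i+1}=0$ and $\det(\rho_i,\rho_{i+1})=1$ for all $i$. For the first four words the indices are cyclic, and the $\rho_i$ go once around the origin. For the last word we set $\rho_{i+2}=-\rho_i$.
\end{itemize}
By (W1), the three cyclic subwords $pqs$ with a given middle letter $q$ define a bijection $p\mapsto s$, from the edges entering the tail of $q$ to the edges leaving the head of $q$.

\subsection{The blocks}
Let $(\widehat\Sigma,\sigma)$ be a thrice-punctured sphere with an area form. We suppose that each end has coordinates $(r,\theta)\in(-\epsilon,\infty)\times\R/\Z$ in which $\sigma=dr\wedge d\theta$, and that there is an involution $c$ with $c^*\sigma=-\sigma$ which is $(r,\theta)\mapsto(r,-\theta)$ on each end. Let $\Sigma$ be the pair of pants obtained by deleting $\{r>0\}$ from the ends.

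Take two copies $B_u,B_v$ of $(\Sigma\times\Sigma,\omega=\sigma\oplus\sigma)$, which we call \emph{blocks}. In each block, label the boundary circles of the first factor by the edges entering the vertex, and those of the second factor by the edges leaving it. An edge $q$ then determines two \emph{walls}: $\Sigma\times\partial_q\Sigma$ in the block at its tail, and $\partial_q\Sigma\times\Sigma$ in the block at its head. A path $pq$ determines a \emph{corner} $\partial_p\Sigma\times\partial_q\Sigma$. Near a corner the block has coordinates $(r_1,\theta_1,r_2,\theta_2)$ with $r_1,r_2\leq 0$.

For each edge $q$ choose a symplectomorphism $\phi$ of $\widehat\Sigma$ and a map $\tau\co\widehat\Sigma\to\R/\Z$ with the following property. If $pqs$ is a subword in which the middle letter has weight $a$, then $\phi$ takes the end $p$ to the end $s$ by $(r,\theta)\mapsto(r,\theta+\mathrm{const})$, and $\tau=-a\theta+\mathrm{const}$ on the end $p$. After shrinking $\epsilon$, such a $\phi$ exists by Moser's theorem, and $\tau$ exists by (W2). The constants may be prescribed arbitrarily.

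Let $\psi_t$ be the flow of the vector field $V$ with $\iota_V\sigma=d\tau$, and define
\[
\Phi_q\co\widehat\Sigma\times(\R\times\R/\Z)\to(\R\times\R/\Z)\times\widehat\Sigma,\qquad
\Phi_q(\xi,r,\theta)=\bigl(-r,\,-\theta+\tau(\xi),\,\phi(\psi_r(\xi))\bigr).
\]
This map is symplectic, since it pulls $dr\wedge d\theta+\sigma$ back to
\[
(dr\wedge d\theta-dr\wedge d\tau)+(\sigma+dr\wedge d\tau).
\]
Near the corner $pq$ it is the affine map
\begin{equation}\label{affine}
(r_1,r_2)\mapsto(-r_2,\,r_1-ar_2),\qquad
(\theta_1,\theta_2)\mapsto(-\theta_2-a\theta_1,\,\theta_1)+\mathrm{const}
\end{equation}
to the coordinates of the corner $qs$.

Let $M$ be the space obtained from $B_u\sqcup B_v$ by identifying the two walls of each edge $q$. We use $\Phi_q$ if $q\neq z$, and the antisymplectic map $(c\times c)\circ\Phi_z$ if $q=z$. The same maps provide charts across the interiors of the walls.

\subsection{The corners}
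By (W1), the corners are identified with one another in five cycles, one for each word. At a corner, the incoming and outgoing walls lie over the rays of the $(r_1,r_2)$-plane spanned by $(0,-1)$ and $(-1,0)$. By (\ref{affine}), the next wall lies over the ray spanned by $(a,1)=-(0,-1)-a(-1,0)$. So when we develop the successive quadrants of a cycle into one plane, the successive walls obey the recursion of (W3). Up to a linear change of coordinates, they lie over the rays spanned by the $\rho_i$.

Consider the return map, that is, the composite of the gluing maps around a cycle. The linear part of (\ref{affine}) in $\theta$ is the inverse transpose of its linear part in $r$, and each letter $z$ contributes a further factor $-1$ in $\theta$.

For each of the first four words, the quadrants therefore tile the plane, and the return map is $(r,\theta)\mapsto(r,\theta+\mathrm{const})$. We choose the constants in (\ref{affine}) so that it is the identity. The corners in the cycle then give one torus in $M$, with a neighborhood $D^2\times T^2$.

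For the word $zw$, the quadrants tile a half-plane, and the return map is $(r,\theta)\mapsto(-r,\theta+\mathrm{const})$. We choose this constant to be $(\frac12,0)$. The two corners then give a torus $T\subset M$ with a neighborhood
\begin{equation}\label{nuT}
\nu T=(D^2\times T^2)\big/\,(r,\theta)\sim\bigl(-r,\theta+(\tfrac12,0)\bigr).
\end{equation}
The involution here is free. As $\nu T$ is a flat $SO(2)$ disc bundle over a torus, it is a trivial bundle.

By (\ref{affine}), these charts are compatible with those along the walls. All transition maps preserve $\omega$ up to sign, so $\omega^2$ orients $M$. The sign changes along a loop which crosses only the wall $z$, and does so once. Finally, the open walls and the tori have Euler characteristic $0$, and each open block has Euler characteristic $1$. We have shown:

\begin{prop}\label{manifold}
$M$ is a closed connected oriented smooth $4$-manifold with $\chi(M)=2$. The forms $\pm\omega$ lift to a symplectic form on a connected double cover $\widehat M$, whose deck transformation is antisymplectic. The torus $T$ has trivial normal bundle, and its preimage in $\widehat M$ is Lagrangian.
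\end{prop}

\section{The fundamental group is finite}\label{group}

Let $G=\pi_1(M\setminus T)$, and let $S\subset G$ be the normal subgroup generated by the fundamental groups of the two open blocks. The complement of all five tori is a graph of spaces over our graph. Putting back one of the tori kills its meridian, and the meridian crosses the walls in the order given by the corresponding word. Collapsing the edge $e$ and eliminating $y=x^{-2}$ and $f=x^4$, we obtain from van Kampen's theorem
\begin{equation}\label{GmodS}
G/S=\langle x,z,w\mid z^2=x^{-4},\ w^2=x^{-5}\rangle .
\end{equation}
Up to conjugacy, the image of $\pi_1(\partial\nu T)$ in this group is generated by $zw$, and the meridian $\mu$ of $T$ maps to $(zw)^2$. Most of this section is devoted to proving that $S$ is cyclic of odd order.

The universal cover of $M\setminus T$ is divided into lifted blocks by lifted walls. Let $\mathcal D$ be the dual graph of this decomposition. It is a connected directed graph with a $G$-action, whose vertices have type $u$ or $v$ and whose edges are labeled by our six letters. Write $G_b$ and $G_\alpha$ for the stabilizers of a vertex $b$ and an edge $\alpha$. The groups $G_b$ generate $S$.

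Fix a symplectic form on the universal cover which lifts $\pm\omega$, and let $\varepsilon\co G\to\{\pm1\}$ record the action of $G$ on it. This character is trivial on $S$. We compose the projection of each lifted block to $\Sigma\times\Sigma$ with $c\times c$ if necessary, so as to make it symplectic. Then all transitions near corners have the linear part shown in (\ref{affine}).

For an edge $\alpha$ with label $q$, let $\gamma_\alpha\in G_\alpha$ be the deck transformation given by the circle $\partial_q\Sigma$ in the block at the tail of $\alpha$. We call $\gamma_\alpha$ the \emph{fiber} of $\alpha$. For $g\in G$ we have $g\gamma_\alpha g^{-1}=\gamma_{g\alpha}^{\varepsilon(g)}$. We shall use the following facts.

\begin{itemize}
\item[(P1)] $G_b=I_bO_b$, where $I_b$ and $O_b$ are the images of the fundamental groups of the first and second factors; these two subgroups commute. The edges entering $b$ with a given label form one $I_b$-orbit. The fibers of the entering edges with any two of the three labels generate $I_b$, and the fibers of three entering edges with distinct labels add up to zero in the abelianization of $I_b$. The same holds for $O_b$ and the edges leaving $b$.
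\item[(P2)] If $\alpha$ goes from $b_0$ to $b_1$, then $\gamma_\alpha\in O_{b_0}\cap I_{b_1}$ and $G_\alpha=I_{b_0}\langle\gamma_\alpha\rangle=O_{b_1}\langle\gamma_\alpha\rangle$. In particular the commutator subgroup of $G_\alpha$ is
\[ N_\alpha:=[I_{b_0},I_{b_0}]=[O_{b_1},O_{b_1}]. \]
\item[(P3)] Every directed path of length two in $\mathcal D$ extends to a bi-infinite directed path $(\alpha_i)$ which periodically spells the word determined by (W1), and for which
\[ \gamma_{\alpha_{i-1}}\gamma_{\alpha_i}^{a_i}\gamma_{\alpha_{i+1}}=1 . \]
For the first four words, this path closes up after one period.
\end{itemize}

Facts (P1) and (P2) hold because a lifted block is a regular cover of a product of pairs of pants (less the corners lying on $T$), and a lifted wall is a regular cover of $\Sigma\times S^1$. For (P3), note that $I_b$ fixes each edge leaving $b$ and $O_b$ fixes each edge entering $b$. So $G_b$ is transitive on pairs consisting of an entering and a leaving edge with given labels, and hence \emph{every} such pair of walls meets at a lifted corner. We obtain $(\alpha_i)$ by circling that corner. In the coordinates $(\theta_1,\theta_2)$, the fibers of the entering and leaving walls are $(-1,0)$ and $(0,1)$, and by (\ref{affine}) the next fiber is $(1,-a)$. This gives the relation.

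It follows from (P1) and (P2) that $G_b$ is generated by the stabilizers of any one entering edge and any one leaving edge. In particular,
\begin{equation}\label{middle}
G_{b_1}\subset\langle G_{b_0},G_{b_2}\rangle\quad\text{for every directed path }b_0\to b_1\to b_2 .
\end{equation}

\subsection{Step 1: The triangles generate nilpotent groups}
By a \emph{triangle} we mean a closed path spelling $xxy$ that arises from (P3). By (\ref{middle}), the group generated by its three vertex stabilizers is generated by any two of them. So two triangles with a common edge give the same group. At a vertex of type $u$, each path $xx$, $xy$ or $yx$ lies in a triangle, and so all the triangles through that vertex give the same group.

Let $\Omega$ be a component of the subgraph of $\mathcal D$ formed by the edges labeled $x,y,e,f$. Every path $ef$ lies in a closed path $efyy$. Hence the vertices of type $u$ in $\Omega$ are connected by edges labeled $x$ and $y$, and all triangles in $\Omega$ give the same group, which we call $S_\Omega$. By (\ref{middle}), $S_\Omega$ contains the stabilizer of every vertex of $\Omega$. As it is generated by these stabilizers, it preserves $\Omega$.

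\begin{lemma}\label{nilp}
The group $S_\Omega$ is nilpotent.
\end{lemma}

\begin{proof}
We first show that if $\alpha\co b_0\to b_1$ is labeled $x$, then $\gamma_\alpha$ centralizes $N=[O_{b_0},O_{b_0}]$. Fix an edge $\eta$ labeled $y$ which enters $b_1$. Let $\beta\co b_1\to b_2$ be any edge labeled $x$ or $y$, and let $\delta\co b_2\to b_0$ complete $\alpha,\beta$ to a triangle. Then $N=N_\delta\subset I_{b_2}$, so $O_{b_2}$ centralizes $N$.

Applying (P3) to the path $\eta,\beta$ shows that $\gamma_\eta\gamma_\beta^a\in O_{b_2}$, so this element centralizes $N$. Here $a=0$ if $\beta$ is labeled $y$ (the subword is $yye$), and $a=1$ if $\beta$ is labeled $x$ (the subword is $yxx$). The first choice shows that $\gamma_\eta$ centralizes $N$. With the second choice, it follows that $\gamma_\beta$ centralizes $N$. So does $\gamma_\delta$, which lies in $I_{b_0}$. Since $\gamma_\alpha\gamma_\beta\gamma_\delta=1$, so does $\gamma_\alpha$.

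Now let $\alpha_1,\alpha_2,\alpha_3$ be a triangle, with labels $x,x,y$. Each $\gamma_{\alpha_i}$ centralizes $N_{\alpha_i}$. We have just seen that $\gamma_{\alpha_1}$ centralizes $N_{\alpha_3}$ and that $\gamma_{\alpha_2}$ centralizes $N_{\alpha_1}$. The three fibers have product $1$, so all of them centralize both $N_{\alpha_3}$ and $N_{\alpha_1}$.

Let $b$ be a vertex of type $u$. An edge labeled $x$ entering $b$ is the edge $\alpha_2$ of some triangle, and then $[I_b,I_b]=N_{\alpha_3}$. An edge labeled $y$ entering $b$ is the edge $\alpha_3$ of some triangle, and then $[I_b,I_b]=N_{\alpha_1}$. By (P1), $[I_b,I_b]$ is therefore central in $I_b$, and hence in $G_b$.

If $\alpha\co b_0\to b_1$ is any edge of a triangle in $\Omega$, it follows that $N_\alpha$ is central in $G_{b_0}$. It is also centralized by $O_{b_1}\subset G_{b_0}$ and by $I_{b_1}$. So it is central in $S_\Omega=\langle G_{b_0},G_{b_1}\rangle$. Modulo the three central subgroups $N_{\alpha_i}$ of a triangle, its three vertex stabilizers are abelian. The groups $G_{\alpha_i}$ generate $S_\Omega$, and any two of them lie in a common vertex stabilizer. So the quotient is abelian.
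\end{proof}

We shall use the standard fact that a subgroup of a nilpotent group which surjects onto the abelianization is the whole group.

\subsection{Step 2: The abelianization of $S_\Omega$}
Let $H$ be the abelianization of $S_\Omega$. Choose a bi-infinite directed path of edges labeled $x$ in $\Omega$, with vertices $u_n$ $(n\in\Z)$, and let $v_n$ be the head of an edge labeled $e$ leaving $u_n$. Write $\sim$ for equivalence under $S_\Omega$. By (P1), the edges with a given label which enter (or leave) a vertex of $\Omega$ are all equivalent. The four closed words then show, in turn, that:
\begin{itemize}
\item an edge $y$ leaving $u_n$ ends at a vertex $\sim u_{n-2}$;
\item an edge $f$ leaving $v_n$ ends at a vertex $\sim u_{n+4}$;
\item a path $zz$ leaving $v_n$ ends at a vertex $\sim v_{n-4}$;
\item a path $ww$ leaving $v_n$ ends at a vertex $\sim v_{n-5}$.
\end{itemize}
The corresponding statements for edges and paths followed backwards hold for the same reason.

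Let $X_n,Y_n,E_n\in H$ be the classes of the fibers of the edges $x,y,e$ leaving $u_n$. Let $F_n,Z_n,W_n\in H$ be those of the edges $f,z,w$ leaving $v_n$. We have the following relations, with their sources.
\[
\begin{array}{ll}
X_n+X_{n+1}+Y_{n+2}=0&\text{(P3) for }xxy,\\
E_n+Y_{n+4}=0&\text{(P3) for }efy,\\
X_n+Y_n+E_n=0&\text{(P1) for the edges leaving }u_n,\\
X_{n-1}+Y_{n+2}+F_{n-4}=0&\text{(P1) for the edges entering }u_n,\\
F_{n-4}+Z_n=0&\text{(P3) for }fez,\\
X_{n-1}-E_n+W_n=0&\text{(P3) for }xew.
\end{array}
\]
Consequently
\begin{equation}\label{EZW}
E_n=X_{n+2}+X_{n+3},\qquad Z_n=X_{n-1}-X_n-X_{n+1},\qquad W_n=E_n-X_{n-1},
\end{equation}
and
\begin{equation}\label{rec}
X_{n+5}+X_{n+4}+X_{n+2}-X_{n+1}-X_n=0 .
\end{equation}
Since $S_\Omega=\langle G_{u_0},G_{u_1}\rangle$, the classes $X_n$ generate $H$. By (\ref{rec}), any five consecutive ones do so.

\begin{lemma}\label{generate}
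For $d=4$ and for $d=5$, the classes $E_n,Z_n,W_n$ with $n\in d\Z$ generate $H$.
\end{lemma}

\begin{proof}
Work modulo these classes. By (\ref{EZW}), for all $n\in d\Z$ we have
\[ X_{n-1}=0,\qquad X_n+X_{n+1}=0,\qquad X_{n+2}+X_{n+3}=0 . \]
If $d=4$, then $X_{-2}=X_{-1}=X_2=X_3=0$. Now (\ref{rec}) with $n=-2$ gives $X_0=0$, and so $X_1=0$.

If $d=5$, then (\ref{rec}) with $n=-1$ gives $X_3=2X_0$. Continuing the recursion, we find
\[ (X_{-1},X_0,\ldots,X_9)=(0,1,-1,-2,2,0,2,-7,7,-7,16)\,X_0 . \]
The relations $X_5+X_6=0$ and $X_9=0$ give $5X_0=16X_0=0$, so $X_0=0$. In both cases five consecutive $X_n$ vanish.
\end{proof}

\subsection{Step 3: All the groups $S_\Omega$ coincide}
Consider a bi-infinite directed path in $\mathcal D$ whose edges are all labeled $z$, or all labeled $w$. Let $v_0$ be any of its vertices, and set up the notation of Step 2 in the component $\Omega$ containing $v_0$. Every second vertex of the path lies in $\Omega$, and these vertices are equivalent to the $v_n$ with $n\in 4\Z$, or $n\in5\Z$ respectively. By Lemmas \ref{nilp} and \ref{generate}, their stabilizers generate $S_\Omega$. By (\ref{middle}), the stabilizers of the remaining vertices also lie in $S_\Omega$.

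So $S_\Omega$ is the group generated by the stabilizers of all the vertices on the path, and this description does not depend on $v_0$. It follows that $S_\Omega=S_{\Omega'}$ whenever $\Omega$ and $\Omega'$ are joined by an edge labeled $z$ or $w$. Since $\mathcal D$ is connected, we conclude:

\begin{lemma}\label{normal}
$S_\Omega=S$ for every $\Omega$. In particular $S$ is nilpotent, with abelianization $H$.
\end{lemma}

\subsection{Step 4: $S$ is cyclic}
Let $G/S$ act on $H$ by conjugation multiplied by $\varepsilon$, so that $g$ takes the class of $\gamma_\alpha$ to the class of $\gamma_{g\alpha}$. The graph $\mathcal D/S$ is the regular cover of our two-vertex graph with group (\ref{GmodS}). Taking the edge from $u_0$ to $v_0$ as base edge, we have $X_n=x^nX_0$. By (\ref{rec}), sending $1$ to $X_0$ identifies $H$ with a quotient ring of
\[ R=\Z[x^{\pm1}]/(P),\qquad P=x^5+x^4+x^2-x-1 . \]
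The classes $E_0,Z_0,W_0$ become
\[ E=x^2+x^3,\qquad Z=x^{-1}-1-x,\qquad W=x^3+x^2-x^{-1}. \]

Put $h=x^4$. The elements $z$ and $w$ act on $H$ as additive automorphisms with $z^2=h^{-1}$ and $w^2=x^{-5}$. In particular $z$ commutes with $h$, and $w$ commutes with $x^5$. Applying (P3) to the subwords $ezz$ and $eww$ gives $E+z(Z)=0$ and $E-W+w(W)=0$. Hence
\begin{equation}\label{zw}
z(Z)=-E,\qquad z(E)=-h^{-1}Z,\qquad w(W)=-x^{-1}.
\end{equation}

Suppose that $A(h)E=B(h)Z$ in $R$, for Laurent polynomials $A$ and $B$. Applying $z$ gives $h^{-1}A(h)Z=B(h)E$ in $H$. Multiplying by $E$, we obtain
\[ B(h)D=0\ \text{ in }H,\qquad\text{where }D=E^2-h^{-1}Z^2 . \]
Two such relations are supplied by the identities
\begin{align*}
(3-2h^{-1})E-(h^2-h+1)Z&=(x^4-x^2+x^{-1}+2x^{-2})P,\\
(h^2-8h+15-7h^{-1})E+(h-3)Z&=(x^6-x^3-6x^2-x+1+3x^{-1}+7x^{-2})P .
\end{align*}
So $D$ is annihilated in $H$ by $h-3$ and $h^2-h+1$, and therefore by $7$. Thus $DH$ is a quotient of the module
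\[ R/(7,x^4-3)=\F_7[x]/(x^2+2x+2)=\F_{49}. \]
(Here $P\equiv x^2+2x+2$ modulo $x^4-3$, and over $\F_7$ this quadratic is an irreducible factor of $x^4-3$.)

Next, $E=x^{-2}(1+x-x^2)$ in $R$, so that
\[ x^3(E+x^{-2}Z)=(1-x)(x^2+x+1),\qquad x^3(E-x^{-2}Z)=-(1+x)(x^2-3x+1). \]
Since $P(\pm1)=1$, the elements $1\pm x$ are units. Hence $D$ is a unit times $(x^2+x+1)(x^2-3x+1)$. Modulo the first quadratic $P\equiv-2x-3$, which has norm $7$. Modulo the second $P\equiv78x-31$, which has norm $-209=-11\cdot19$. So the order of $H/DH$ divides $7\cdot11\cdot19$.

We claim that $DH=0$. Otherwise $DH\cong\F_{49}$. This field is generated by $x^5=3x$, so it is a simple $\Z[x^{\pm5}]$-module, whereas the composition factors of $H/DH$ have prime order. The finite ring $H$ therefore splits as $\F_{49}\times H/DH$, and the splitting is preserved by $w$, which commutes with $x^5$. On the first factor $w$ is multiplication by a scalar $\lambda\in\F_{49}$. We have $\lambda^2=x^{-5}$, and $\lambda W=-x^{-1}$ by (\ref{zw}), so $W^2=x^3$. But in $\F_{49}$ one has $W=3-3x$, $W^2=-2-x$ and $x^3=4+2x$. This contradiction proves the claim.

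So $H$ has squarefree order, and is cyclic. As $S$ is nilpotent, we obtain:

\begin{prop}\label{cyclic}
The group $S$ is cyclic, of order dividing $7\cdot11\cdot19$.
\end{prop}

\subsection{Step 5: Filling in the torus $T$}
Let $\pi=\pi_1(M)=G/\langle\!\langle\mu\rangle\!\rangle$. Its quotient by the image of $S$ is
\[ \Gamma=\langle x,z,w\mid z^2=x^{-4},\ w^2=x^{-5},\ (zw)^2=1\rangle . \]
In $\Gamma$, put $t=zw=w^{-1}z^{-1}$, $\alpha=z^2$ and $\beta=w^2$, and let
\[ \alpha'=t\alpha t^{-1}=w^{-1}\alpha w,\qquad\beta'=t\beta t^{-1}=z\beta z^{-1}. \]
Since $\alpha$ and $\beta$ are powers of $x$, they commute. Conjugating by $z$, $w^{-1}$ and $t$, we see that each of $\alpha,\alpha'$ commutes with each of $\beta,\beta'$. Moreover
\[ \beta'\alpha\beta\alpha'=zw\,(wz)^2\,zw=1 . \]
So $\alpha\alpha'=(\beta'\beta)^{-1}$, and this element commutes with both $\alpha$ and $\beta$. Hence the group $A=\langle\alpha,\alpha',\beta,\beta'\rangle=\langle\alpha,\beta,\beta'\rangle$ is abelian.

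The group $A$ is normalized by $t$. It is also normalized by $z$, which fixes $\alpha$ and exchanges $\beta$ and $\beta'$. It contains $x=\alpha\beta^{-1}$. So $A$ is normal in $\Gamma$, and $\Gamma/A$ is a quotient of $(\Z/2)^2$. Now $A$ is generated by $x$ and $x'=txt^{-1}$. The displayed relation says that $(xx')^9=1$. The element $x^{20}=z^{-10}=w^{-8}$ is central, so $x'^{20}=x^{20}$. Thus $x^{360}=1$, and $A$ is finite.

Together with Proposition \ref{cyclic} and the equality $\chi(M)=2$, this proves part (i) of Theorem \ref{main}:

\begin{prop}\label{finite}
The group $\pi$ is finite and solvable, and $M$ is a rational homology sphere.
\end{prop}

We note also that there is a surjection
\begin{equation}\label{nine}
\Gamma\to\Z/9,\qquad x\mapsto1,\quad z\mapsto-2,\quad w\mapsto2 .
\end{equation}

It remains to establish two properties of $T$. Let $M^\circ$ be the complement of the interior of $\nu T$, and let $\widetilde M$ be the universal cover of $M$.

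\begin{prop}\label{torus}
\begin{itemize}
\item[(i)] There is a trivialization $\nu T\cong S^1\times S^1\times D^2$ for which the loop $m=\{pt\}\times S^1\times\{pt\}\subset\partial\nu T$ is contractible in $M^\circ$.
\item[(ii)] Each component $T_i$ of the preimage of $T$ is nonzero in $H_2(\widetilde M;\Q)$.
\end{itemize}
\end{prop}

\begin{proof}
(i) In (\ref{nuT}), a torus $\{r\}\times T^2\subset\partial\nu T$ with generic $r$ lies in an open block. So its fundamental group $\Lambda$ maps into $S$. The projection to $T$ identifies $\Lambda$ with a subgroup of index two in $\pi_1(T)$. Since $n=|S|$ is odd, the map $\Lambda\to S$ extends to a homomorphism $\pi_1(T)\to S$. Since $S$ is cyclic, $\pi_1(T)$ has a basis $m_1,m_2$ with $m_1$ in the kernel of this extension.

The classes $m_1$, $m_1+nm_2$ and $2m_1+nm_2$ are primitive and lie in the kernel. They represent all three nonzero classes modulo $2$, so one of them lies in $\Lambda$. This gives a loop in $\partial\nu T$ which is trivial in $G$ and projects to a primitive class on $T$. Any such loop is homotopic to $m$ for a suitable trivialization.

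(ii) Let $G_0=\ker(G\to\pi)=\pi_1(\widetilde M\setminus\bigcup T_i)$. The element $\mu\in G_0$ is a meridian of a component $T_1$. Choose $g\in G$ mapping to $x^{20}$, which is central in the group (\ref{GmodS}). Then $g\mu g^{-1}\mu^{-1}$ lies in $S\cap G_0$, and so has finite order. Hence the meridians of $T_1$ and $gT_1$ agree up to sign in $H_1(G_0;\Q)$.

The stabilizer of $T_1$ is the image of $\pi_1(\partial\nu T)$, which is killed by (\ref{nine}). The element $x^{20}$ is not killed by (\ref{nine}), so $gT_1\neq T_1$. The second map in the exact sequence
\[ H_2(\widetilde M;\Q)\to\bigoplus\nolimits_i\Q\to H_1(G_0;\Q) \]
is therefore not injective. The first map is given by the intersection numbers with the $T_i$, so some $T_i$ is rationally nontrivial. As $\pi$ permutes the $T_i$ transitively, they all are.
\end{proof}

\section{Knot surgery changes only the smooth structure}\label{surgery}

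For a knot $K\subset S^3$ with exterior $C_K$, we follow \cite{FS1} and form
\[ M_K=M^\circ\cup(S^1\times C_K). \]
The gluing uses the trivialization of Proposition \ref{torus}(i). It matches the first circle factors, takes the meridian of $K$ to $m$, and takes the longitude of $K$ to $\mu$. For the unknot $U$ we have $M_U=M$.

\subsection{The homeomorphism type}
Suppose that $K$ is slice, and let $C\subset S^3\times[0,1]$ be the exterior of a smooth concordance from $U$ to $K$. (Concordances are used in a similar way in \cite{K}.) Then
\[ \mathcal W=(M^\circ\times[0,1])\cup(S^1\times C) \]
is a smooth cobordism from $M$ to $M_K$.

The fundamental groups of $C_U$, $C_K$ and $C$ are each normally generated by the meridian, which is contractible in $M^\circ$. By van Kampen's theorem, the fundamental groups of $M$, $M_K$ and $\mathcal W$ are therefore all equal to $G/\langle\!\langle\mu\rangle\!\rangle=\pi$, compatibly with the inclusions. Moreover $\pi_1(C)\to\pi$ is trivial. So for $J=U$ or $K$, excision gives
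\[ C_*(\mathcal W,M_J;\Z\pi)=\Z\pi\otimes_{\Z[\pi_1S^1]}\bigl(C_*(\R)\otimes_\Z C_*(C,C_J;\Z)\bigr). \]
The complex $C_*(C,C_J;\Z)$ is acyclic, and the Whitehead group of $\pi_1S^1$ is zero. Hence $\mathcal W$ is an $s$-cobordism. The topological $s$-cobordism theorem holds in this dimension for finite fundamental groups \cite[Theorem 7.1A]{FQ}. Thus:

\begin{prop}\label{homeo}
If $K$ is slice, then $M_K$ is smoothly $s$-cobordant and homeomorphic to $M$.
\end{prop}

\subsection{The diffeomorphism type}
Suppose in addition that $K$ is fibered, of genus $g>0$. Since $\pi_1(C_K)\to\pi$ is trivial, the universal cover $\widetilde M_K$ is obtained from $\widetilde M$ by replacing a neighborhood of each $T_i$ with a copy $Q_i$ of $S^1\times C_K$, again with the longitude of $K$ glued to the meridian of the torus. Both covers have Euler characteristic $2|\pi|$ and signature zero, so $b^+=b^-=|\pi|-1>1$. We identify their homology groups by means of the universal cover of $\mathcal W$. Then $[T_i]$ is the image of a generator of $H_2(Q_i;\Z)\cong\Z$.

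By Proposition \ref{manifold}, $\widetilde M$ has a symplectic form $\omega$ for which the $T_i$ are Lagrangian. By Proposition \ref{torus}(ii), some real cohomology class is nonzero on every $T_i$. Orient the $T_i$ so that this class is positive on each of them. In particular
\[ \Theta:=\sum\nolimits_i[T_i]\neq0 . \]
Represent the cohomology class by a closed form $\eta$ which restricts to an area form on each $T_i$. As in \cite{G}, for small $\delta>0$ the forms $\omega\pm\delta\eta$ are symplectic, and they make the $T_i$ symplectic with opposite orientations.

Since $K$ is fibered, the surgery along $T_i$ is a symplectic sum \cite{FS1}. The other summand is the product of $S^1$ with the zero-surgery on $K$. This is a surface bundle over $T^2$ with symplectic fibers, and the sum is taken along a symplectic section. Performing the sums with $\omega+\delta\eta$ gives a symplectic form $\omega_+$ on $\widetilde M_K$. Performing them with $\omega-\delta\eta$, and with the negatives of the forms on the other summands, gives a second form $\omega_-$ on the same oriented manifold. (The device of orienting the tori in different ways is borrowed from \cite{MT}.)

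Let $\kappa_\pm$ be the canonical classes of $\omega_\pm$. Outside the $Q_i$ both forms are deformations of $\omega$. So $\kappa_+-\kappa_-$ is Poincar\'e dual to a class $\sum n_i[T_i]$, and $n_i$ is found by evaluating a relative class on a fiber surface $F\subset C_K\subset Q_i$. To do this, trivialize the canonical bundle of $\omega$ near $T_i$, and use this trivialization along $\partial Q_i$. For $\omega_+$, the sum replaces a symplectic normal disc of $T_i$ by the symplectic surface $F$, and the normal bundles of both are trivialized by the direction of the factor $S^1$. So the relative canonical class takes the value $\chi(D^2)-\chi(F)=2g$ on $F$. For $\omega_-$, the same holds with the orientation of $F$ reversed. Thus $n_i=4g$, and
\begin{equation}\label{diff}
\kappa_+-\kappa_-=4g\,PD(\Theta).
\end{equation}

Recall that a closed oriented smooth $4$-manifold $N$ with $b^+>1$ has a finite set of Seiberg--Witten basic classes, which is preserved by orientation-preserving diffeomorphisms \cite{W}. The canonical class of any symplectic form inducing the orientation is a basic class \cite{T}. If $b^+(N),b^-(N)>1$, let $d(N)$ be the largest divisibility, modulo torsion, of a nontorsion difference of two basic classes of $N$, the maximum being taken over both orientations. (Set $d(N)=0$ if there is no such difference.) This is a finite diffeomorphism invariant, and (\ref{diff}) gives:

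\begin{prop}\label{div}
If $K$ is slice and fibered of genus $g>0$, then $\widetilde M_K$ is symplectic and $d(\widetilde M_K)\geq4g$.
\end{prop}

Let $K_n$ be the connected sum of $n$ square knots, which is slice and fibered of genus $2n$. By Proposition \ref{homeo}, every $M_{K_n}$ is smoothly $s$-cobordant and homeomorphic to $M$. By Proposition \ref{div}, $d(\widetilde M_{K_n})\geq8n$. Along a subsequence these numbers are distinct, so the universal covers, and hence the manifolds $M_{K_n}$, are pairwise nondiffeomorphic. This completes the proof of Theorem \ref{main}.

\section{Proof of the corollaries}\label{cors}

\begin{proof}[Proof of Corollary \ref{sums}]
The manifolds $N_n=M_{K_n}\#k(S^1\times S^3)\#l\overline{\mathbb{C}P^2}$ are all homeomorphic to the manifold in the statement. The manifold $N_n$ has a cover of degree $|\pi|$ of the form
\[ N_n'=\widetilde M_{K_n}\,\#\,k|\pi|\,(S^1\times S^3)\,\#\,l|\pi|\,\overline{\mathbb{C}P^2}. \]
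We now call a class basic if its Seiberg--Witten invariant is nonzero after the insertion of suitable classes from $H_1$. The set of such classes is still finite, and we define $d$ using it.

Blowing up $\omega_+$ and $\omega_-$ adds the same sum of exceptional classes to $\kappa_+$ and $\kappa_-$. Connected sum with $S^1\times S^3$ leaves the Seiberg--Witten invariant unchanged once the new circle is inserted \cite{OS}. So $d(N_n')\geq8n$ by (\ref{diff}). A closed manifold has only finitely many covers of a given degree, so each diffeomorphism type contains only finitely many of the $N_n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{quadric}]
Take the symplectic double cover $\widehat M$ of Proposition \ref{manifold}, with its free antisymplectic deck transformation $\iota$. Its fundamental group is finite by Proposition \ref{finite}, and nontrivial by (\ref{nine}). So $\widehat M$ is neither rational nor ruled. It has Euler characteristic $4$ and signature zero, so $b^+=b^-=1$.

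Since $b_2(M)=0$, the involution $\iota$ acts as $-1$ on $H_2(\widehat M;\Q)$. Represent a given integral class by a surface $F$ whose projection to $M$ is a generic immersion. Then $\iota$ permutes the points of $F\cap\iota F$ freely, preserving their signs, and so $[F]^2=-[F]\cdot[\iota F]$ is even. The intersection form is therefore that of $S^2\times S^2$. In particular there is no class of square $-1$, and $\widehat M$ is minimal.
\end{proof}

\end{document}
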